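\documentclass[a4paper,11pt,oneside]{amsbook}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rc}{\rho_{\mathrm c}}
\newcommand{\pd}{\partial}
\newcommand{\co}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{section}{chapter}
\numberwithin{equation}{section}

\begin{document}
\title{Mean-field bounds for the quantum Ising model\\
\large The bubble condition and the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\chapter*{Summary}

Bj\"ornberg and Grimmett proved that the phase transition of the quantum Ising model is sharp, and that the magnetization obeys mean-field lower bounds with exponents $1/2$ and $1/3$. We determine when these two bounds are both attained. Let $D$ be the dimension of the lattice at positive temperature, and one more than this in the ground state.

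When $D\le4$ we improve the bound on the critical magnetization by a factor tending to infinity. This holds for every ferromagnetic interaction of finite range. When $D\ge5$ we prove matching upper bounds for the nearest-neighbour model, and when $D=4$ we do so up to logarithms. This confirms a conjecture in Bj\"ornberg's thesis.

Chapter~\ref{ch3} shows that the bounds are attained if and only if the critical bubble diagram is finite. Chapter~\ref{ch4} shows that it is infinite when $D\le4$. Neither argument uses reflection positivity.

\chapter{Introduction and background}

Mean-field theory predicts that the magnetization of a ferromagnet grows like a square root as the coupling passes its critical value, and like a cube root when a field is applied at that value. Rigorous proofs of sharpness show that the true magnetization is at least this large. Physical arguments say more: the prediction should be correct above four space--time dimensions, and too small otherwise. This work is about that dividing line for a quantum magnet.

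\section{Quantum and space--time Ising models}

Let $J:\ZZ^d\to[0,\infty)$ be even, with $J_0=0$, and with finite support generating $\ZZ^d$. The transverse field Ising model has Hamiltonian
\[
H=-\lambda\sum_{\{u,v\}}J_{v-u}\sigma^{(3)}_u\sigma^{(3)}_v-\delta\sum_u\sigma^{(1)}_u-\gamma\sum_u\sigma^{(3)}_u .
\]
In the \emph{nearest-neighbour} model, $J$ is the indicator of the unit vectors. Fix the inverse temperature $\beta\in(0,\infty]$. The path integral representation is an Ising model on $\ZZ^d\times\mathbb S_\beta$, where $\mathbb S_\beta$ is the circle of length $\beta$ and $\mathbb S_\infty=\RR$; see \cite[Section 3.1]{thesis}. Integrals over this space use counting measure times Lebesgue measure. Put
\[
D=d\quad\text{if }\beta<\infty,\qquad D=d+1\quad\text{if }\beta=\infty .
\]
We assume $D\ge2$, so that there is a phase transition.

Let $M(\lambda,\delta,\gamma)$ be the infinite-volume magnetization, and $M_+$ its limit as $\gamma\downarrow0$. Let $G(x)=\co{\sigma_0\sigma_x}$ be the infinite-volume two-point function with free boundary condition and $\gamma=0$. The \emph{susceptibility} and the \emph{bubble diagram} are
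\[
\chi=\int G(x)\,dx,\qquad B=\int G(x)^2\,dx .
\]
When $\delta=1$ we omit it and write $\rho$ for $\lambda$. Let $\rc=\inf\{\rho:M_+(\rho)>0\}$.

The main result of \cite{thesis}, joint with Grimmett \cite{bg}, is that $\chi(\rho)<\infty$ exactly when $\rho<\rc$, that $G$ then decays exponentially, and that
\begin{equation}\label{lower}
M(\rc,\gamma)\ge c\gamma^{1/3},\qquad M_+(\rho)\ge c(\rho-\rc)^{1/2}
\end{equation}
for small positive $\gamma$ and $\rho-\rc$. See \cite[Theorems 3.1.2 and 3.5.1--3.5.4]{thesis}. As noted there, the proofs apply to general translation-invariant interactions. Crawford and Ioffe \cite{ci} obtained sharpness independently, and the classical case is due to Aizenman, Barsky and Fern\'andez \cite{abf}.

\section{Statement of the main results}

\begin{theorem}\label{lowthm}
Let $D\le4$. For every finite-range $J$ we have $B(\rc)=\infty$, and
\begin{equation}\label{mdiv}
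M(\rc,\gamma)/\gamma^{1/3}\to\infty\qquad\text{as }\gamma\downarrow0 .
\end{equation}
If $M_+(\rc)=0$, then also
\begin{equation}\label{cdiv}
(\rc-\rho)\chi(\rho)\to\infty\qquad\text{as }\rho\uparrow\rc .
\end{equation}
\end{theorem}

For the nearest-neighbour model, $M_+(\rc)=0$ is known when $D\ge3$ \cite{vanish} and when $d=1$ \cite[Theorem 4.1.1]{thesis}.

\begin{theorem}\label{highthm}
Consider the nearest-neighbour model with $D\ge4$. Let $\kappa=1$ if $D=4$, and $\kappa=0$ if $D\ge5$. For small positive $\gamma$ and $t$,
\begin{equation}\label{upper}
M(\rc,\gamma)\le C\gamma^{1/3}|\log\gamma|^{\kappa},\qquad
M_+(\rc+t)\le Ct^{1/2}|\log t|^{3\kappa/2}.
\end{equation}
\end{theorem}

Thus, for this model, the bounds \eqref{lower} are both attained up to constants if and only if $D\ge5$. Theorem~\ref{highthm} proves the conjecture on high-dimensional exponents in \cite[Remark 3.5.5]{thesis}, which is raised again in \cite{irb}. Both theorems rest on the following criterion.

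\begin{theorem}\label{critthm}
Let $J$ have finite range, and let $D\ge2$.
\begin{enumerate}
\item[(i)] If $B(\rc)<\infty$, then \eqref{upper} holds with $\kappa=0$.
\item[(ii)] If $B(\rc)=\infty$, then \eqref{mdiv} holds, and so does \eqref{cdiv} provided $M_+(\rc)=0$.
\end{enumerate}
\end{theorem}

The closest earlier results are these. For the classical model, Theorems~\ref{highthm} and~\ref{critthm}(i) are due to Aizenman and Fern\'andez \cite{af}, whose dilution idea we use. For the quantum model, Bj\"ornberg \cite{irb} proved an infrared bound and found the susceptibility exponent when $D\ge4$; see also \cite{ks}. Duminil-Copin and Panis \cite{dp} proved that the bubble diverges for the classical nearest-neighbour model on $\ZZ^3$ and $\ZZ^4$. That a divergent bubble reduces the four-point function was shown on $\ZZ^4$ by Aizenman and Duminil-Copin \cite{adc}, and extended in \cite{panis}. These last three works use reflection positivity and reflections exchanging the coordinate axes. The quantum model has no symmetry exchanging space with time, and our argument is different.

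Theorem~\ref{lowthm} falls short of the physical prediction. One expects both bounds in \eqref{lower} to improve by a power when $D\le3$, and by the cube root of a logarithm when $D=4$. We obtain no rate in \eqref{mdiv}, and we do not prove that $M_+(\rc+t)/\sqrt t$ is unbounded when $D\le4$.

\section{Outline}

Chapter~\ref{ch2} discretizes time and proves inequalities which are uniform in the mesh. The main one is a lower bound on the effect of deleting a set of vertices. Chapter~\ref{ch3} applies it to two different random sets, giving Theorems~\ref{highthm} and~\ref{critthm}. Chapter~\ref{ch4} proves that the bubble diverges when $D\le4$, which completes Theorem~\ref{lowthm}.

\chapter{Random currents and pivotal edges}\label{ch2}

\begin{quote}
{\it Summary.} We approximate the space--time model by classical models, recall the double random-current representation, and estimate the effect of deleting edges.
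\end{quote}

\section{Definitions and basic facts}

The Ising model on a finite graph with edge weights $\tau_e\in(0,1)$ gives $\sigma$ a probability proportional to $\prod_{e=uv}(1+\tau_e\sigma_u\sigma_v)$. We use the Griffiths, {\sc ghs} and Lebowitz inequalities freely.

Let $\beta_n=\beta$ if $\beta<\infty$, and $\beta_n=2n$ otherwise. For $\eps$ dividing $\beta_n$, let
$\TT=(\ZZ/2n\ZZ)^d\times(\eps\ZZ/\beta_n\ZZ)$. It carries
\begin{itemize}
\item \emph{horizontal} edges from $(u,t)$ to $(v,t)$, of weight $\eps\lambda J_{v-u}$;
\item \emph{vertical} edges from $(u,t)$ to $(u,t+\eps)$, of weight $e^{-2\eps\delta}$.
\end{itemize}
Each vertex is also joined to a ghost-site $\Gamma$ with weight $\tanh\eps\gamma$. Edges of weight zero are omitted. On $\TT$ we write $\int dx=\eps\sum_x$ and $|K|=\int_K dx$. Each edge $e$ of $\TT$ is \emph{based} at one endpoint $u_e$, chosen in a translation-invariant way.

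Throughout, $\lambda\in[\rc/2,2\rc]$, $\delta\in[1,2]$, $\gamma\in[0,1]$, and $n$ is large. Positive constants $c,C$ may depend on $d,J,\beta$, but not on these parameters, $n$ or $\eps$. Put $r_e=1$ for horizontal edges and $r_e=2\eps$ for vertical edges. Then
\begin{equation}\label{re}
1-\tau_e^2\le4r_e,\qquad r_e\tau_e\le C\eps .
\end{equation}

Let $M_n$ be the magnetization on $\TT$, and $\chi_n=\pd_\gamma M_n$. Let $g(x,y)=g(y-x)$ be the two-point function on $\TT$ \emph{at zero field}, and $B_n=\int g^2$. As $\eps\downarrow0$ the model converges to the space--time model on a torus \cite[Section 2.2.2]{thesis}. We take $\eps=\eps_n\to0$ so fast that their one- and two-point functions differ by at most $e^{-n}$, uniformly in the parameters. We use three standard facts.
\begin{enumerate}
\item If $\gamma>0$ then $M_n\to M$ \cite[Section 3.5]{thesis}.
\item If $\chi(\lambda,\delta)<\infty$, then $g$ decays exponentially, uniformly in $n$, and converges to $G$. This follows from the Lieb inequality, as in \cite[Theorems 3.5.1 and 3.5.2]{thesis}. Integrals of $g$ and its convolutions then converge too.
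\item We have $g(u,v)\ge c$ when $u,v$ are neighbours, or are on one vertical line within distance $1$, by comparison with the model on two short segments. Hence $B_n\ge c$, and $g(x,u)\le Cg(x,v)$ for neighbours $u,v$.
\end{enumerate}
Also, $G$ is an increasing limit of continuous increasing functions of $\lambda$, so it is left-continuous in $\lambda$. In particular $\chi(\rho)\uparrow\infty$ as $\rho\uparrow\rc$.

\section{The double random-current representation}

In this section the graph is arbitrary and finite. Write $\co{xy}$ for $\co{\sigma_x\sigma_y}$, and similarly for more spins. A superscript indicates deleted edges or vertices, and $\co{xy}^K=0$ if $x\in K$ or $y\in K$. Let
\[
U(x,y,z,w)=\co{xy}\co{zw}+\co{xz}\co{yw}+\co{xw}\co{yz}-\co{xyzw}.
\]

For an edge set $\eta$, let $\pd\eta$ be its set of odd vertices and $\tau^\eta=\prod_{e\in\eta}\tau_e$. Put $Z=\sum_{\pd\eta=\varnothing}\tau^\eta$. The measure $\mu_{xy}$ gives weight $\tau^{\eta_1}\tau^{\eta_2}/Z^2$ to each pair with $\pd\eta_1=\{x\}\triangle\{y\}$ and $\pd\eta_2=\varnothing$. The edges of $\eta_1\cup\eta_2$ are then declared open, and each other edge is opened independently with probability $\tau_e^2$. This is the trace of two random currents. Its total mass is $\co{xy}$, and $P=\mu_{xx}$ is a probability measure. We also write $\mu_{xy}(\cdot)$ and $P(\cdot)$ for integrals.

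Let $\cC(A)$ be the union of the open clusters meeting $A$. Under $\mu_{xy}$ write $\cC=\cC(x)$, which contains $y$. The event that $\cC$ has vertex set $K$, with a given configuration on the edges meeting $K$, has weight
\begin{equation}\label{weight}
W=(Z^K/Z)^2\prod_{e\text{ meeting }K}w_e .
\end{equation}
Here $w_e=\tau_e$ if $e\in\eta_1\triangle\eta_2$, $w_e=\tau_e^2$ for other open edges, and $w_e=1-\tau_e^2$ for closed edges. The rest of the configuration has law $P^K$. We may therefore sum over two disjoint clusters in either order. For example, if the event $\mathcal A$ depends only on the open edges of $\cC$,
\begin{equation}\label{exch}
\mu_{xy}(\mathcal A,\ \cC\cap A=\varnothing)=P\bigl(\mu_{xy}^{\cC(A)}(\mathcal A)\bigr).
\end{equation}
Harris' inequality will always be applied conditionally on $\eta_1,\eta_2$.

\begin{lemma}\label{known}
For all vertices $x,y,z,w,u,v$, and every vertex set $K\not\ni x$,
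\begin{gather}
\co{xz}\co{zy}=\mu_{xy}(z\in\cC)=P\bigl(\co{xy}-\co{xy}^{\cC(z)}\bigr),\label{one}\\
U(x,y,z,w)=2\mu_{zw}\bigl(\co{xy}-\co{xy}^{\cC}\bigr),\label{four}\\
\mu_{xy}(u,v\in\cC)\le\co{uv}\bigl(\co{xu}\co{vy}+\co{xv}\co{uy}\bigr),\label{two}\\
\co{xy}-\co{xy}^K\le\sum_{a\notin K,\ b\in K}\tau_{ab}\co{xa}^K\co{by}.\label{sl}
\end{gather}
\end{lemma}

\begin{proof}
All four are known. The first two follow from the switching lemma \cite{aiz}. The third appears in \cite[Appendix A]{adc}. To check it, note that by switching its left side is $\co{xyuv}\co{uv}-\mu_{xy}((\co{uv}^{\cC})^2)$. By \eqref{four}, this equals its right side minus $\mu_{xy}((\co{uv}-\co{uv}^{\cC})^2)$. For $y\in K$, \eqref{sl} is the Simon--Lieb inequality in the form of \cite{dt}. For $y\notin K$, attach a pendant vertex to $y$, add it to $K$, and apply that case.
\end{proof}

An open edge is \emph{pivotal} under $\mu_{xy}$ if closing it disconnects $x$ from $y$. Let $\pi_e(x,y)=\mu_{xy}(e\text{ pivotal})$.

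\begin{lemma}\label{piv}
Let $e=uv$. Then $\co{xy}$ is concave in $\tau_e$, and $\pi_e(x,y)=\tau_e\,\pd\co{xy}/\pd\tau_e$. Moreover,
\begin{gather}
\pi_e(x,y)\le\co{xy}-\co{xy}^e\le2\pi_e(x,y),\label{del}\\
\pi_e(x,y)\le\tau_e\bigl(\co{xu}\co{vy}+\co{xv}\co{uy}\bigr).\label{leb}
\end{gather}
\end{lemma}

\begin{proof}
Put $a=\co{uv}^e\in[0,1]$ and $b=\co{xyuv}^e-a\co{xy}^e\ge0$. Then $Z/Z^e=1+\tau_ea$ and $\co{xy}=\co{xy}^e+\tau_eb/(1+\tau_ea)$. By parity, a pivotal $e$ lies in $\eta_1\setminus\eta_2$. Deleting it leaves a configuration with sources $x,y,u,v$ in which $x\nleftrightarrow y$, and conversely. Switching gives $\pi_e=\tau_eb/(1+\tau_ea)^2$. The claims follow, with \eqref{leb} by Lebowitz' inequality.
\end{proof}

The next result is a form of the Aizenman--Graham inequality \cite{ag}.

\begin{lemma}\label{aglem}
With the sum over oriented edges,
\[
U(x,y,z,w)\le2\co{xy}\co{xz}\co{xw}+2\sum_{(u,v)}(1-\tau_{uv}^2)\,\pi_{uv}(x,z)\co{vy}\co{vw}.
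\]
\end{lemma}

\begin{proof}
In \eqref{four}, the event $x\in\cC$ gives the first term. Otherwise apply \eqref{sl} with $K=\cC$. Summing over the clusters in the other order,
\[
\mu_{zw}\bigl(\co{xu}^{\cC};v\in\cC\bigr)=\mu_{xu}\bigl(\co{zv}^{\cC}\co{vw}^{\cC}\bigr)\le\co{vw}\,\mu_{xu}\bigl(\co{vz}^{\cC}\bigr).
\]
The last integral is the weight of configurations with sources $x,u$ in one cluster and $v,z$ in another. Adding the closed edge $e=uv$ to $\eta_1$ makes it pivotal for $x,z$, and multiplies the weight by $\tau_e/(1-\tau_e^2)$.
\end{proof}

Now distinguish a vertex $\Gamma$, possibly isolated, and let $\mu'_{xy}$ be the restriction of $\mu_{xy}$ to $\{\Gamma\notin\cC\}$. Write $e\in\cC$ if $e$ is an open edge of $\cC$. For a set $F$ of edges not meeting $\Gamma$, put
\[
R_{xy}(F)=\sum_{e\in F}\mu'_{xy}(e\text{ pivotal})-\sum_{e,f\in F,\ e\ne f}\mu'_{xy}(e,f\in\cC).
\]

\begin{lemma}[Dilution]\label{dil}
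For $x,y\ne\Gamma$,
\[
\co{xy}-\co{xy}^F\ge R_{xy}(F),\qquad
\co{x\Gamma}-\co{x\Gamma}^F\ge\sum_y\tau_{y\Gamma}R_{xy}(F).
\]
\end{lemma}

\begin{proof}
Deleting from the graph an edge $e=uv\notin\cC$ cannot decrease the weight \eqref{weight}. If $e$ meets $K$, this is clear. Otherwise it follows from
\[
Z/Z^e=1+\tau_e\co{uv}^e\ge1+\tau_e\co{uv}^{K,e}=Z^K/Z^{K,e}.
\]
Order $F$, and let $F(e)$ be the set of edges before $e$. We obtain
\[
(\mu'_{xy})^{F(e)}(e\text{ pivotal})\ge\mu'_{xy}\bigl(e\text{ pivotal},\ f\notin\cC\text{ for all }f\in F(e)\bigr).
\]
The right sides sum to at least $R_{xy}(F)$. Deleting the edges one at a time and using \eqref{del} gives the first claim.

For the second, take a configuration counted on the left, and add $y\Gamma$ to $\eta_1$. Its weight is multiplied by at least $\tau_{y\Gamma}$, and $e$ becomes pivotal for $x,\Gamma$. We can recover $y$, since $y\Gamma$ is the only open edge by which $x$ first reaches $\Gamma$. So $\pi_e^{F(e)}(x,\Gamma)\ge\sum_y\tau_{y\Gamma}(\mu'_{xy})^{F(e)}(e\text{ pivotal})$, and we conclude in the same way.
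\end{proof}

\section{Inequalities on the torus}

Return to $\TT$. Let $\xi(x)=\int\co{xy}^{\cC(\Gamma)}dy$, and note that $\co{xy}^{\cC(\Gamma)}\le g(x,y)$. By \eqref{one}, $\chi_n=P(\xi(0))$. Define
\[
X=P\bigl(\xi(0)^2\bigr),\qquad
\Pi=\frac1\eps\sum_{e:\,u_e=0}r_e\iint\mu'_{xy}(e\text{ pivotal})\,dx\,dy .
\]
Then $X\ge\chi_n^2$, with equality when $\gamma=0$. Write $\Pi=\Pi_h+\Pi_v$ for the contributions of horizontal and vertical edges.

When $\gamma=0$, Lemmas~\ref{piv} and~\ref{aglem}, with \eqref{re} and translation invariance, give
\begin{gather}
\lambda\,\pd_\lambda\chi_n=\Pi_h,\qquad-\pd_\delta\chi_n=\Pi_v,\qquad\Pi\le C\chi_n^2,\label{deriv}\\
\iiint U(0,y,z,w)\,dy\,dz\,dw\le2\chi_n^3+C\chi_n^2\,\Pi .\label{ubound}
\end{gather}
For general $\gamma$, apply Lemma~\ref{aglem} off $\cC(\Gamma)$ with $y=w=0$, so that its left side is $2\co{x0}\co{0z}$. Integrating over $x,z$ and using \eqref{exch},
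\begin{equation}\label{agb}
X\le B_n\chi_n+CB_n\Pi .
\end{equation}

\begin{proposition}\label{thin}
There is a constant $C_0$ with the following property. For $K\subseteq\TT$ and $\theta:\TT\to[0,1]$, put
\[
\Theta(K)=\Pi\int_K\theta-C_0X\iint_{K\times K}\theta(u)\theta(v)g(u,v)\,du\,dv .
\]
Then
\begin{align}
\iint\bigl(\co{xy}-\co{xy}^K\bigr)\,dx\,dy&\ge\Theta(K),\label{thin1}\\
\int\bigl(\co{x\Gamma}-\co{x\Gamma}^K\bigr)\,dx&\ge\eps^{-1}\tanh(\eps\gamma)\,\Theta(K).\label{thin2}
\end{align}
\end{proposition}

\begin{proof}
We first show that, for distinct edges $e,f$ of $\TT$,
\begin{equation}\label{twoedge}
\iint\mu'_{xy}(e,f\in\cC)\,dx\,dy\le C\tau_e\tau_f\,X\,g(u_e,u_f).
\end{equation}
By \eqref{exch} we may work off $\cC(\Gamma)$ and then average. Replace $e=uv$ by two edges of weight $\sqrt{\tau_e}$ meeting at a new vertex $m$, and call $e$ open if both halves are. This does not change the measure. The conditional mean of $\sigma_m$ given the other spins is $\sqrt{\tau_e}(\sigma_u+\sigma_v)/(1+\tau_e)$. Do the same for $f$, and apply \eqref{two} to the two midpoints. Since $P(\xi(a)\xi(b))\le X$ for all $a,b$, we obtain \eqref{twoedge}.

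Now put each edge $e$ based in $K$ into $F$ independently, with probability $r_e\theta(u_e)$. By \eqref{twoedge} and \eqref{re}, the mean of $\iint R_{xy}(F)$ is at least $\Theta(K)$. Since $\co{\cdot}^K\le\co{\cdot}^F$, Lemma~\ref{dil} finishes the proof.
\end{proof}

\chapter{The bubble condition}\label{ch3}

\begin{quote}
{\it Summary.} Deleting a cluster with two sources gives upper bounds on the magnetization. Deleting a sourceless cluster shows that mean-field behaviour is impossible when the bubble diverges.
\end{quote}

\section{Upper bounds on the magnetization}

\begin{proposition}\label{mup}
If $\chi(\lambda,\delta)<\infty$, then $M(\lambda,\delta,\gamma)\le CB(\lambda,\delta)\gamma^{1/3}$.
\end{proposition}

\begin{proof}
We have $U(x,\Gamma,0,z)=2M_n^3-\co{\sigma_0;\sigma_x;\sigma_z}$. In \eqref{four} the event $\Gamma\in\cC$ contributes exactly $2M_n^3$. Therefore
\[
-\pd_\gamma\chi_n=2\iint\mu'_{0z}\bigl(\co{x\Gamma}-\co{x\Gamma}^{\cC}\bigr)\,dx\,dz .
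\]
By \eqref{exch}, \eqref{one}, \eqref{two} and translation invariance,
\[
\int\mu'_{0z}(|\cC|)\,dz=X,\qquad\int\mu'_{0z}\Bigl(\iint_{\cC\times\cC}g\Bigr)dz\le2B_nX .
\]
So \eqref{thin2}, with $\theta$ constant, gives
\[
-\pd_\gamma\chi_n\ge2\eps^{-1}\tanh(\eps\gamma)\,X\bigl(\theta\Pi-2C_0\theta^2B_nX\bigr).
\]
If $\chi_n\ge2B_n$, then $\Pi\ge cX/B_n$ by \eqref{agb}. Taking $\theta$ to be a small multiple of $B_n^{-2}$, we find
\[
-\pd_\gamma\chi_n\ge c\gamma X^2/B_n^3\ge c\gamma\chi_n^4/B_n^3 .
\]
As $\chi_n$ decreases in $\gamma$, integration gives $\chi_n\le\max\{2B_n,CB_n\gamma^{-2/3}\}$. Integrate once more and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{critthm}(i) and~\ref{highthm}]
On space--time tori one has $\pd_\lambda M\le CM\pd_\gamma M$ by {\sc ghs}. For the nearest-neighbour model, \cite[Theorem 3.3.8]{thesis} also gives $-\pd_\delta M\le2M(1-M^2)^{-1}\pd_\gamma M$, and $M\le1-c$ in our parameter range. Integrating along straight lines, as in \cite{af}, we have for small $t>0$ and $\gamma>0$
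\begin{align}
M(\lambda+t,\delta,\gamma)&\le M\bigl(\lambda,\delta,\gamma+CtM(\lambda+t,\delta,\gamma)\bigr),\label{ex1}\\
M(\lambda,\delta,\gamma)&\le M(\lambda,\delta+t,\gamma+Ct).\label{ex2}
\end{align}
If $B(\rc)<\infty$, then $M(\rc,\gamma)\le M(\rc-\gamma,C\gamma)\le CB(\rc)\gamma^{1/3}$ by \eqref{ex1} and Proposition~\ref{mup}.

For the nearest-neighbour model, the infrared bound of \cite{irb} states that, when $\chi<\infty$,
\[
0\le\hat G(k,l)\le\frac{48}{2\lambda\sum_j(1-\cos k_j)+l^2/2\delta}.
\]
Also $\hat G\le\chi$. By Plancherel's identity, $B(\rc)<\infty$ if $D\ge5$, while $B\le C\log(2+\chi)$ if $D=4$.

Let $D=4$, and put $y(s)=1/\chi(\rc e^{-s},1+s)$. Integrate \eqref{deriv} and \eqref{agb} in $s$ and let $n\to\infty$. We see that $y$ is Lipschitz, and that $y'\ge c/B-Cy\ge c\sqrt y$ almost everywhere while $y$ is small. Hence $y(s)\ge cs^2$, and $B(\rc e^{-s},1+s)\le C|\log s|$. By \eqref{ex1} and \eqref{ex2},
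\[
M(\rc,\gamma)\le M(\rc e^{-\gamma},1+\gamma,C\gamma)\le C\gamma^{1/3}|\log\gamma| .
\]

This proves the first bound of \eqref{upper} in all cases. Put $m=M_+(\rc+t)$, so that $m\ge c\sqrt t$. Letting $\gamma\downarrow0$ in \eqref{ex1} gives $m\le M(\rc,Ctm)\le C(tm)^{1/3}|\log t|^\kappa$. This is the second bound.
\end{proof}

\section{Consequences of a divergent bubble}

\begin{lemma}\label{small}
Suppose $B(\rc)=\infty$ and $M_+(\rc)=0$. With $\delta=1$ and $\gamma=0$,
\[
\lim_{\rho\uparrow\rc}\ \limsup_{n\to\infty}\ \Pi/\chi_n^2=0 .
\]
\end{lemma}

\begin{proof}
Take $K=\cC(0)$ in \eqref{thin1} and average under $P$. By \eqref{one} the left side becomes exactly $\chi_n^2$, and $P(u\in\cC(0))=g(u)^2$. Using \eqref{two} for the last term,
\begin{equation}\label{var}
\frac{\Pi}{\chi_n^2}\int\theta g^2\le1+2C_0\,\cE_g(\theta,\theta),
\end{equation}
where $\cE_g(\theta,\theta')=\iint\theta(u)\theta'(v)g(u)g(v)g(u-v)^2\,du\,dv$.

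Let $G$ be the critical two-point function. It tends to $0$ at infinity, because $\limsup_{\|x\|\to\infty}G(x)\le M_+(\rc)$. The function $I(r)=\int_{\|x\|\le r}G^2$ tends to infinity and is $O(r^D)$. Hence $I(2r)\le2^{D+1}I(r)$ for arbitrarily large $r$. We can therefore choose successive disjoint annuli $A_j=\{l_j<\|x\|\le m_j\}$, with each $l_j$ as large as we wish, such that
\[
b_j:=\int_{A_j}G^2\ge1,\qquad I(2m_j)\le Cb_j .
\]
Put $\theta_j=b_j^{-1}1_{A_j}$. From $2G(u)G(v)\le G(u)^2+G(v)^2$ we get $\cE_G(\theta_j,\theta_j)\le I(2m_j)/b_j\le C$. Also,
\[
\sum_{i<j}\cE_G(\theta_i,\theta_j)\le C\Bigl(\sup_{A_j}G\Bigr)\sum_{i<j}\int\theta_iG\le1
\]
if $l_j$ is large enough. So $\theta=k^{-1/2}(\theta_1+\dots+\theta_k)$ satisfies $\int\theta G^2=\sqrt k$ and $\cE_G(\theta,\theta)\le C$. It has bounded support. Insert it in \eqref{var}, and let $n\to\infty$ and then $\rho\uparrow\rc$. The upper limit is at most $C/\sqrt k$, and $k$ is arbitrary.
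\end{proof}

\begin{proof}[Proof of Theorem~\ref{critthm}(ii)]
If $M_+(\rc)>0$ then \eqref{mdiv} is trivial, so suppose $M_+(\rc)=0$. Fix $\alpha>0$. By Lemma~\ref{small}, $\limsup_n\Pi/\chi_n^2\le\alpha$ for all $\rho<\rc$ close to $\rc$. By \eqref{deriv} and Fatou's lemma, $1/\chi$ is Lipschitz, and $1/\chi(\rho)\le C\alpha(\rc-\rho)$ for such $\rho$. This proves \eqref{cdiv}.

By the Lee--Yang theorem, as in \cite{newman}, the zero-field mean of $\exp(\gamma\int\sigma_x\,dx)$ equals $\prod_j(1+a_j\gamma^2)$ for some $a_j>0$. Take the logarithmic derivative, and use $1/(1+x)\ge1-x$. This gives
\[
M_n(\rho,\gamma)\ge\gamma\chi_n-\tfrac16\gamma^3\iiint U(0,y,z,w)\,dy\,dz\,dw,
\]
where the coefficients on the right are at zero field. By \eqref{ubound} and monotonicity,
\[
M(\rc,\gamma)\ge\gamma\chi(\rho)-C\alpha\gamma^3\chi(\rho)^4
\]
once $\rho$ is so close to $\rc$ that also $\chi(\rho)\ge1/\alpha$. For small $\gamma$ we may choose $\rho$ with $\chi(\rho)=(2C\alpha\gamma^2)^{-1/3}$. Then $M(\rc,\gamma)\ge c(\gamma/\alpha)^{1/3}$, and \eqref{mdiv} follows.
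\end{proof}

\chapter{Divergence of the bubble diagram}\label{ch4}

\begin{quote}
{\it Summary.} We remove clusters one at a time, and follow the susceptibility and the spread of the two-point function. If the bubble is finite, the spread is almost diffusive. This forces $D\ge5$.
\end{quote}

Throughout this chapter we assume $B(\rc)<\infty$, and constants may depend on its value. We take $\gamma=0$ and $\lambda\le\rc$.

\section{Varying the transverse field}

\begin{lemma}\label{dirlem}
For each $a>0$ there is $a'>0$ such that, for large $n$, if $\Pi\ge a\chi_n^2$ and $\chi_n\ge1/a'$, then $\Pi_v\ge a'\chi_n^2$.
\end{lemma}

\begin{proof}
We may assume $\Pi_h\ge a\chi_n^2/2$. Let $f$ be the vertical edge just above $0$. Fix a small $\ell_0>0$. For $\ell\in\eps\ZZ\cap(0,\ell_0]$, let $I$ be the vertical segment with top vertex $0$ and $|I|=\ell$, and let $f'=f'(\ell)$ be the vertical edge just below $I$.

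Apply Lemma~\ref{dil} and \eqref{twoedge} to the horizontal edges based in $I$. This gives
\[
\iint\bigl(\co{xy}-\co{xy}^I\bigr)\ge\ell\,\Pi_h-C\ell^2\chi_n^2 .
\]
Once $f,f'$ are deleted, the edges leaving $I$ have total weight at most $C\ell$. For $x,y\notin I$, apply \eqref{sl} first from $x$ and then from $y$. Adding the terms with $x$ or $y$ in $I$,
\[
\iint\bigl(\co{xy}^{f,f'}-\co{xy}^I\bigr)\le C\ell^2\chi_n^2+2\ell\chi_n .
\]
If $\ell_0$ is small and $\chi_n$ is large, in terms of $a$, then \eqref{del} gives
\begin{equation}\label{dir1}
\tfrac14a\ell\chi_n^2\le2\iint\bigl(\pi_{f'}+\pi_f^{f'}\bigr).
\end{equation}
Now
\[
\mu_{xy}(f\text{ pivotal},\,f'\text{ closed})=(1-\tau_{f'}^2)(Z^{f'}/Z)^2\,\pi_f^{f'}\ge c\eps\,\pi_f^{f'}.
\]
Let $N$ be the number of closed edges among the $f'(\ell)$. Multiply \eqref{dir1} by $\eps$ and sum over $\ell$. For every $k\ge1$,
\begin{align*}
ca\ell_0^2\chi_n^2&\le\Pi_v+\iint\mu_{xy}(N;f\text{ pivotal})\\
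&\le(k+1)\Pi_v+k^{-1}\iint\mu_{xy}(N^2;0\in\cC).
\end{align*}
Given $\eta_1,\eta_2$, the variable $N$ is a sum of independent indicators, with mean at most $8\ell_0$. By Harris' inequality and \eqref{one}, the last integral is at most $C\chi_n^2$. Choose $k$ large.
\end{proof}

From now on $\lambda=\rc$ and $\delta=1+s$, with $s\in(0,1]$. We write $G_s$, $g_s$, $\chi(s)$ and $B(s)$ accordingly. Put
\[
Q(s)=1+\int G_s\,(G_s*G_s)^2,\qquad q_j=2^{-j}Q(2^{-j}).
\]

\begin{lemma}\label{qlem}
We have $c/s\le\chi(s)\le C/s$, and $\sum_j\sqrt{q_j}<\infty$.
\end{lemma}

\begin{proof}
Take first $\lambda<\rc$, and $n$ so large that $B_n\le C$ for all $\delta\ge1$. Put $y=1/\chi_n$. By \eqref{deriv}, $0\le\pd_\delta y\le C$. By \eqref{agb} and Lemma~\ref{dirlem}, $\pd_\delta y\ge c$ while $y\le c$. Integrate, and let $n\to\infty$ and then $\lambda\uparrow\rc$. This gives the first claim.

Let $h_0=G_1$ and $h_k=G_{2^{-k}}-G_{2^{1-k}}\ge0$. Define $b_k$ in the same way from $B$. Then
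\[
\sum_kb_k<\infty,\qquad\|h_k\|_1\le C2^k,\qquad\|h_k+\dots+h_j\|_2^2\le b_k+\dots+b_j .
\]
Young's inequality bounds $\int f_1(f_2*f_3)(f_4*f_5)$ by the $L^1$ norm of any one factor times the $L^2$ norms of the other four. Expand each factor in $Q(2^{-j})$ as $h_0+\dots+h_j$, and group the terms by their least index $k$. We get
\[
q_j\le2^{-j}+C\sum_{k\le j}2^{k-j}(b_k+\dots+b_j)^2 .
\]
Hence $\sqrt{q_j}\le2^{-j/2}+C\sum_{i\le j}2^{(i-j)/2}b_i$, which is summable.
\end{proof}

In the next two sections we fix $s_*>0$ and consider $s\ge s_*$. Let $Q_n$ be $Q$ with $g$ in place of $G$. We take $n$ so large that $B_n\le C$ and $c/s\le\chi_n(s)\le C/s$ on $[s_*,1]$, and that $Q_n(2^{-k})\le2Q(2^{-k})$ whenever $2^{-k}\ge s_*/2$. By monotonicity, only finitely many limits are involved. No constant below depends on $s_*$.

\section{Removing clusters}

Sample a configuration from $P$ at parameter $s$. Give each vertex an independent Poisson clock of rate $\eps$. Let $S_t$ be the union of the clusters in which no clock has rung by time $t$. We keep $s+t\le1$, and write $E$ for expectation over the configuration and the clocks.

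By \eqref{weight}, given the history of $S$ up to time $t$, the configuration in $S_t$ has the sourceless law on that graph. So $S_t$ is a Markov chain: at rate $\eps$, each remaining vertex $z$ removes a cluster $\cC(z)$ sampled in $S_t$. Let $\Sigma_t(x,y)$ be the two-point function on $S_t$, and zero if $x$ or $y$ is not in $S_t$. This kernel is positive semidefinite. By \eqref{one}, its drift is exactly
\begin{equation}\label{drift}
-\int\Sigma_t(x,z)\Sigma_t(z,y)\,dz .
\end{equation}
The covariance in Eldan's stochastic localization \cite{eldan} has the same drift, and this suggested the construction. Here the process stays among zero-field ferromagnets.

\begin{lemma}\label{prod}
For all $k\ge1$ and all vertices $x_i,y_i$,
\[
E\prod_{i=1}^k\Sigma_t(x_i,y_i)\le\prod_{i=1}^kg_{s+t/2k}(x_i,y_i).
\]
\end{lemma}

\begin{proof}
Divide $[0,t]$ into $k$ equal intervals. Let $F_i$ be the set of vertical edges based at vertices whose clock rings in the $i$th interval. These sets are independent, and $\Sigma_t(x,y)\le\co{xy}^{F_i}$. After deletion of $F_i$, the vertical weights are independent with mean $e^{-2\eps(1+s+t/2k)}$. Apply Jensen's inequality to one edge at a time, using Lemma~\ref{piv}.
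\end{proof}

Let $\xi_t(x)=\int\Sigma_t(x,y)\,dy$. Write $\phi$ and $v$ for the mean and variance of $\xi_t(0)$, and let a prime denote $\pd_t$.

\begin{lemma}\label{ode}
We have $-\phi'=\phi^2+v$, so that $\phi\le1/t$. Moreover,
\[
v'\le-2\phi v+C(s+t)^{-2}Q_n(s+t/14).
\]
\end{lemma}

\begin{proof}
By \eqref{drift}, $\xi$ has drift $-\Sigma\xi$. Translation invariance gives $-\phi'=E\xi(0)^2$. Next,
\[
v'=-2E\bigl[(\xi(0)-\phi)(\Sigma\xi)(0)\bigr]+\int E\Delta_z^2\,dz ,
\]
where $\Delta_z$ is the decrease of $\xi(0)$ when $\cC(z)$ is removed. Write $\Sigma\xi=\phi\xi+\Sigma(\xi-\phi)$. By translation invariance and positive semidefiniteness, the first term is at most $-2\phi v$.

By \eqref{sl} in $S_t$,
\[
\Delta_z\le\xi(0)1_{\{0\in\cC(z)\}}+\sum_{a\notin\cC(z),\ b\in\cC(z)}\tau_{ab}\Sigma(0,a)\xi(b).
\]
Each edge $ab$ in the sum is closed. Given $S_t$, Harris' inequality and \eqref{two} show that two distinct edges $ab$, $a'b'$ both occur with probability at most
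\[
2(1-\tau_{ab}^2)(1-\tau_{a'b'}^2)\,\Sigma(z,b)\Sigma(b,b')\Sigma(b',z).
\]
Similarly, one edge occurs with probability at most $(1-\tau_{ab}^2)\Sigma(z,b)^2$, and $0\in\cC(z)$ with probability $\Sigma(z,0)^2$. Every term in the resulting bound on the square has at most seven factors $\Sigma$, counting each $\xi$ as one. Also $\tau_e(1-\tau_e^2)\le C\eps$. So Lemma~\ref{prod}, with $h=g_{s+t/14}$, gives
\[
\int E\Delta_z^2\,dz\le C\|h\|_1^2\Bigl(B_n+B_n^2+\int h\,(h*h)^2\Bigr),
\]
as required.
\end{proof}

To bound $v$ we shall restart the process from a larger value of $s$. The next lemma controls the cost.

\begin{lemma}\label{lip}
We have $|\pd_s\phi|\le Ct^{-2}$ and $|\pd_sv|\le Ct^{-3}$.
\end{lemma}

\begin{proof}
By \eqref{exch}, $\phi=\int\mu_{0y}(e^{-t|\cC|})\,dy$. Let $N$ be the number of closed vertical edges meeting $\cC$. We claim that the weight \eqref{weight} satisfies
\begin{equation}\label{logw}
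|\pd_s\log W|\le C(|\cC|+N).
\end{equation}
In $\prod w_e$, an open vertical edge contributes at most $4\eps$, and a closed one at most $1$. Next,
\[
\pd_s\log Z=-2\eps\sum_{e=xx'\text{ vertical}}\frac{\tau_e\co{xx'}^e}{1+\tau_e\co{xx'}^e},
\]
and likewise for $Z^K$. The edges meeting $K$ contribute at most $4|K|$ to the difference. By \eqref{sl} and Cauchy--Schwarz, the others contribute at most
\[
2\eps\sum_{e=xx'}\ \sum_{a\notin K,\,b\in K}\tau_{ab}\,g(x,a)g(b,x')\le2B_n\sum_{a\notin K,\,b\in K}\tau_{ab}\le C(|K|+N).
\]
This proves \eqref{logw}.

Given $\eta_1,\eta_2$, explore $\cC$ one edge at a time. At most $2|\cC|/\eps$ vertical edges are examined, and each is closed with conditional probability at most $8\eps$. The usual exponential supermartingale gives $\mu_{0y}(e^{N-32|\cC|})\le1$. Hence $\mu_{0y}(N=m>64|\cC|)\le e^{-m/2}$. The cluster meets at most $N+|\cC|/\beta_n$ vertical lines and has height at most $|\cC|$, so this event also forces $\|y\|\le Cm$.

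It follows that $\{N>64|\cC|\}$ contributes at most $C$ to $|\pd_s\phi|$ and to $|\pd_s\phi'|$. On its complement use \eqref{logw} and
\[
\int\mu_{0y}\bigl(|\cC|^ke^{-t|\cC|}\bigr)\,dy\le Ct^{-k}\int\mu_{0y}\bigl(e^{-t|\cC|/2}\bigr)\,dy\le Ct^{-k-1},\qquad k=1,2 .
\]
Thus $|\pd_s\phi|\le Ct^{-2}$ and $|\pd_s\phi'|\le Ct^{-3}$. Finally, $v=-\phi'-\phi^2$.
\end{proof}

\section{Concentration of the susceptibility}

\begin{proposition}\label{conc}
There are $j_0$ and numbers $a_j\in(0,1]$, independent of $s_*$ and $n$, such that $\sum_{j\le m}a_j=o(\log m)$ and the following holds. If $j\ge j_0$ and $2^{-j-1}<s+t\le2^{-j}$, then
\[
\phi\ge c2^j,\qquad\sqrt v\le Ca_j\phi .
\]
\end{proposition}

\begin{proof}
For large $j$, let $L=L_j$ be the largest integer in $[0,4\log_2j]$ with $q_j+\dots+q_{j+L}\le2^{-L}$. Then $L_j\to\infty$. Put $a_j=2^{-L_j/2}$, and $a_j=1$ for the remaining $j$. By maximality,
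\[
a_j\le2j^{-2}+2\sum_{j\le k\le j+4\log_2j}\sqrt{q_k}
\]
for large $j$. Hence $\sum_{j\le m}a_j\le C+C\sum_{k\le Cm}\sqrt{q_k}\log(k+2)$. This is $o(\log m)$ by Lemma~\ref{qlem}.

First start the process from $s'=\max\{s,2^{-j-L}\}$, and run it for times $r\in[0,t]$. Put $V=v/\phi^2$, which starts at $0$. Since $(1/\phi)'=1+V$, we have $c(s'+r)\le1/\phi\le C(s'+r)$ as long as $V\le1$. Until then, Lemma~\ref{ode} gives
\[
V'\le CQ_n(s'+r/14)+CV^2/(s'+r).
\]
The interval $[s',s'+t]$ lies in $[2^{-j-L},2^{1-j}]$. So the first term has integral at most $C(q_j+\dots+q_{j+L})\le C2^{-L}$. The running maximum $V^*$ therefore satisfies
\[
V^*\le C2^{-L}+C(L+1)(V^*)^2 .
\]
For large $L$, continuity forces $V\le2C2^{-L}$ throughout. This proves the result if $s'=s$.

If $s'>s$, then $t\ge2^{-j-2}$. By Lemma~\ref{lip}, replacing $s'$ by $s$ changes $\phi$ by at most $C2^{j-L}$, and $v$ by at most $C2^{2j-L}$. The result follows for large $j$.
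\end{proof}

\section{Proof of Theorem~\ref{lowthm}}

We now compare the spread of the two-point function with the susceptibility. Comparisons of this kind along the temperature parameter are used in high dimensions in \cite{dmps}. Below, $p\in\RR^D$ is a momentum; when $\beta<\infty$ its time component is zero.

\begin{proposition}\label{diff}
For all $p$ and all small $s$,
\[
\chi(s)-\hat G_s(p)\le C|p|^2s^{-2}|\log s|^{1/4}.
\]
\end{proposition}

\begin{proof}
Work first on $\TT$, with $p$ in its dual group. Put
\[
\zeta=\int(1-\cos p\cdot y)\Sigma_t(0,y)\,dy,\qquad m=E\zeta,\qquad w(s)=\chi_n(s)-\hat g_s(p).
\]
By \eqref{drift} and translation invariance,
\[
-m'=E\Bigl[\xi(0)^2-\Bigl|\int e^{ip\cdot y}\Sigma_t(0,y)\,dy\Bigr|^2\Bigr]\le2E[\xi(0)\zeta]\le2\phi m+2\sqrt{v\,E\zeta^2}.
\]
Lemma~\ref{prod} gives $\sqrt{E\zeta^2}\le w(s+t/4)$. Since $-\phi'\ge\phi^2$, the term $2\phi m$ cancels on dividing by $\phi^2$:
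\begin{equation}\label{ratio}
-(m/\phi^2)'\le2\sqrt v\,\phi^{-2}\,w(s+t/4).
\end{equation}

Let $t_0=2^{-j_0-1}$ and $s\le t_0$. Write $a(r)=a_j$ for $2^{-j-1}<r\le2^{-j}$. At $t=0$ we have $m/\phi^2\ge cs^2w(s)$. At $t=t_0$ we have $m\le w(t_0/2)$ and $\phi\ge c$. Integrating \eqref{ratio} with the help of Proposition~\ref{conc},
\[
s^2w(s)\le Cw(t_0/2)+C\int_0^{t_0}a(s+t)\,(s+t)\,w(s+t/4)\,dt .
\]
Let $n\to\infty$. The same inequality then holds for $w(s)=\chi(s)-\hat G_s(p)$ and every $p$. It holds for every $s\in(0,t_0]$, since $s_*$ was arbitrary.

By exponential decay, $w(r)\le C|p|^2$ for $r\ge t_0/2$. Put $f(r)=r^2w(r)$ and $\bar a(r)=\sup_{[r,4r]}a$. Substituting $r=s+t/4$,
\[
f(s)\le C|p|^2+C\int_s^{t_0}\bar a(r)f(r)\,\frac{dr}r .
\]
Now $\int_s^{t_0}\bar a(r)\,dr/r=o(\log|\log s|)$ as $s\downarrow0$. The result follows from Gr\"onwall's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lowthm}]
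Let $D\le4$, and suppose $B(\rc)<\infty$. By Lemma~\ref{qlem}, there is $R>1$ with $\chi(Rs)\le\chi(s)/4$ for small $s$. By Proposition~\ref{diff}, $\hat G_s(p)\ge\chi(s)/2$ whenever $|p|^2\le cs|\log s|^{-1/4}$. For such $p$ we have $\hat G_s(p)-\hat G_{Rs}(p)\ge c/s$. Since $G_s\ge G_{Rs}\ge0$, Plancherel's identity gives
\[
B(s)-B(Rs)\ge\|G_s-G_{Rs}\|_2^2\ge cs^{-2}\bigl(s|\log s|^{-1/4}\bigr)^{D/2}\ge c|\log s|^{-1/2}.
\]
Sum over $s=R^{-j}$ for large $j$. The left sides sum to at most $B(\rc)$, while the right sides diverge. This contradiction shows that $B(\rc)=\infty$. The remaining claims are Theorem~\ref{critthm}(ii).
\end{proof}

\end{document}
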